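\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate,fullpage}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{cor}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newcommand{\ed}{\operatorname{ed}}
\newcommand{\sk}{\operatorname{sk}}
\newcommand{\Fq}{\mathbb{F}_q}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\bits}{\{0,1\}}

\begin{document}

\title{Correcting a Constant Fraction of Edit Errors: \\ Gilbert--Varshamov Redundancy with Efficient Decoding}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study binary codes that correct a fraction $\delta$ of adversarial insertions, deletions and substitutions, in the regime where $\delta$ is a small constant. The greedy argument gives codes with redundancy $(2+o(1))\,\delta\log(1/\delta)$, and no smaller leading constant is known. The best published efficient codes that we know of have redundancy $O(\delta\log^2(1/\delta))$. We construct codes with redundancy $2\delta\log(1/\delta)+O(\delta(\log\log(1/\delta))^2)$ and a deterministic polynomial-time decoder that corrects every admissible error pattern. The construction is probabilistic, and the encoder uses a random seed. For every message, all but an exponentially small fraction of the seeds are good, even against an adversary who sees the seed. A variant with a deterministic encoder has leading constant $4$. The proof has two parts. The first is an algebraic geometry sketch that recovers a vector from soft information using twice its description length. The second is a synchronization method that costs a constant number of bits per edit.
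\end{abstract}

\section{Introduction}

We consider a binary channel that receives a codeword $c\in\bits^n$ and may output any word $y$ with
\begin{equation}
\ed(c,y)\le t .
\end{equation}
Here $\ed$ is the edit distance, the least number of insertions, deletions and substitutions that turn one word into the other. The output is chosen by an adversary. We work in the \emph{high-rate} regime, where $t=\delta n$ for a small constant $\delta$ and $n\to\infty$.

The basic question in this regime is how small the redundancy $1-k/n$ of a code with $2^k$ codewords can be. Sphere packing shows that it is at least $\delta\log(1/\delta)-O(\delta)$. The greedy argument of Gilbert, Varshamov and Levenshtein \cite{Lev} achieves
\begin{equation}\label{eq:GV}
2\delta\log(1/\delta)+O(\delta),
\end{equation}
but gives no efficient algorithms. Polynomial-time codes with redundancy $O(\delta\log^2(1/\delta))$ were constructed in \cite{CJLW,Hae}. In this paper we attain the leading term of \eqref{eq:GV}, including its constant, in polynomial time. A code for $t$ edits has Hamming distance greater than $2t$. A smaller constant would therefore improve the leading term of the Gilbert--Varshamov bound for high-rate binary codes, which to our knowledge is open.

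Our encoder is randomized, but the setting differs from that of randomized document exchange \cite{Hae}, where the edits must be independent of the random bits. Here the adversary knows the code, the message and the seed, and the decoder shares no secret with the encoder.

\subsection{Main Contributions}

\begin{enumerate}[i)]
\item Theorem \ref{thm:soft} gives a sketch for a vector whose symbols the receiver can describe using prefix codes of its own choice. If the total description length is at most $hN$ bits, a sketch of about $2hN$ bits suffices for list recovery in polynomial time, however unevenly that length is spread over the $N$ symbols. The same bits also serve as a universal hash.

\item Theorem \ref{thm:edit} gives a sketch of $(2+o(1))\,t\log(1/\delta)$ bits for edit errors. For all but an exponentially small fraction of strings, it determines the string from every word within $t$ edits. The main step is to align the received word with the string at a cost of $O(t)$ bits. An ordinary hash of each block would cost about $\log(1/\delta)$ bits per edit, which is too much.

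\item Theorem \ref{thm:main}, the main result, turns this sketch into a code that attains the leading term of \eqref{eq:GV}. Corollary \ref{cor:det} removes the randomness from the encoder at the price of doubling the redundancy.
\end{enumerate}

Table \ref{tab:summary} compares these results with earlier ones. Our codes are sampled rather than explicit, and their lengths form a sparse infinite sequence. The running times are polynomial for each fixed $\delta$, with very large constants and with an exponent that depends on $\delta$.

\begin{table}[t]
\centering
\begin{tabular}{|l|c|c|c|c|}
\hline
 & Greedy \cite{Lev} & \cite{CJLW,Hae} & Theorem \ref{thm:main} & Corollary \ref{cor:det}\\
\hline
Redundancy & $(2+o(1))\delta L$ & $O(\delta L^2)$ & $(2+o(1))\delta L$ & $(4+o(1))\delta L$\\
\hline
Construction & Exhaustive & Explicit & Probabilistic & Probabilistic\\
\hline
Encoder & Table & Deterministic & Randomized & Deterministic\\
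\hline
Running time & Exponential & Polynomial & Polynomial & Polynomial\\
\hline
\end{tabular}
\caption{Codes for a fraction $\delta$ of edits, with $L=\log(1/\delta)$. All the decoders are deterministic.}
\label{tab:summary}
\end{table}

\subsection{Related Work}

\paragraph{Efficient codes for edit errors} Schulman and Zuckerman \cite{SZ} gave the first efficient codes of positive rate for a constant fraction of edits. Redundancy $\tilde O(\sqrt\delta)$ was obtained in \cite{GW,GL}. The closest earlier results are those of Cheng, Jin, Li and Wu \cite{CJLW} and of Haeupler \cite{Hae}. We use their codes to protect our sketch, and we follow them in masking the message so that it looks random. For a constant number of deletions, Sima, Gabrys and Bruck \cite{SGB} achieved twice the greedy redundancy, and Corollary \ref{cor:det} uses their idea of reducing modulo a well-chosen integer. For substitutions alone, subfield subcodes of algebraic geometry codes attain the leading term of \eqref{eq:GV} \cite{KT}.

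\paragraph{Algebraic list decoding} Our interpolation step uses the \emph{hidden derivatives} of Brakensiek, Chen, Putterman, Zhang and Zheng \cite{BCPZZ}, who introduced them to list decode Reed--Solomon codes up to capacity; see also \cite{HKS}. We apply the method on a curve, with multiplicities that depend on soft information as in Koetter and Vardy \cite{KV}. Other recent work on list decoding algebraic geometry codes includes \cite{AG1,AG2}, which we do not use. Kopparty \cite{Kop} solves the differential equations of list decoding by power series. Our characteristic is far smaller than the degree of the solution, so we instead count truncations of solutions, in the spirit of Oesterl\'e \cite{Oes}. We prune them with pseudorandom constraints, as do Guruswami and Xing \cite{GX}. The use of random coordinate maps to reach the Gilbert--Varshamov bound goes back to Thommesen \cite{Tho}.

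\paragraph{Synchronization} We align two words by a maximum monotone matching, and we bound false matches by a self-matching property, following \cite{HS,CJLW}. Our fingerprints combine substring statistics \cite{Ukk} with the random quantizers of Wyner--Ziv coding \cite{WZ}. The use of graph colorings as sketches is due to Orlitsky \cite{Orl}.

\subsection{Performance Metrics}

A \emph{scheme} consists of an encoder, which maps a message in $\bits^k$ and a seed to a word in $\bits^n$, and a deterministic decoder. A seed is \emph{good} for a message if the decoder returns both of them from every $y$ within $t$ edits of their encoding. The \emph{failure probability} of the scheme is the maximum, over messages, of the fraction of seeds that are not good. If it is less than one, the encodings with good seeds form an ordinary code with at least $2^k$ words and minimum edit distance greater than $2t$.

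\paragraph*{Notation} We write $\log$ for the binary logarithm, $L=\log(1/\delta)$, and $x(s,s']$ for the substring of $x$ in positions $s+1,\dots,s'$. Constants in $O(\cdot)$ are absolute unless they carry a subscript. Constants in $\Omega(\cdot)$, and the polynomials that bound running times, may depend on $\delta$. Throughout, $\delta$ is sufficiently small and the lengths are sufficiently large in terms of $\delta$.

For $0<m\le\ell$, the number of words of length $\ell$ within $m$ edits of a given word is at most
\begin{equation}\label{eq:ball}
V_\ell(m)=(45\ell/m)^m ,
\end{equation}
and we set $V_\ell(0)=1$. Indeed, the given word may be assumed to have length at most $2\ell$. For integer $m$, an edit script is specified by a multiset of $m$ positions and one of five operations for each (delete, flip, insert $0$, insert $1$, do nothing). This gives at most $\binom{3\ell}{m}5^m$ scripts. The function $V_\ell$ is increasing on $[0,\ell]$, which covers non-integer $m$.

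\section{Sketching with Soft Information}\label{sec:soft}

In this section the sender holds a vector $u=(u_1,\dots,u_N)$. For each position the receiver holds a \emph{cost function} $c_i$, with values in $\{0,1,2,\dots\}\cup\{\infty\}$, that satisfies Kraft's inequality $\sum_a2^{-c_i(a)}\le1$. We think of $c_i(a)$ as the length of the shortest description of $a$ in a prefix code. The sender does not know the cost functions.

\subsection{An Algebraic Geometry Sketch}\label{sec:ag}

Let $S$ be a large integer, let $p$ be a prime in $[2^S,2^{S+1}]$, and let $q=p^2$. We use the function fields of Garcia and Stichtenoth \cite{GS}. For each $\nu\ge1$, with $N=(p-1)p^\nu$, their tower provides a function field $\cF$ over $\Fq$ and a separating element $\xi\in\cF$ with the following properties.
\begin{itemize}
\item The genus $g$ and the degree $[\cF:\Fq(\xi)]$ are at most $N/(p-1)$.
\item There are distinct rational places $P_\infty,P_1,\dots,P_N$. The only pole of $\xi$ is $P_\infty$, and $\xi-\xi(P_i)$ is a local parameter at $P_i$.
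\end{itemize}
Bases of the Riemann--Roch spaces $\cL(mP_\infty)$, for $m=O_S(N)$, can be computed in polynomial time \cite{Shum}.

Given a \emph{budget} $h\in(0,S/2]$, set
\begin{equation}\label{eq:params}
d=\lfloor p/S\rfloor,\qquad \lambda=\ln d,\qquad \mu_0=\ln\big(8(\lambda+2)^3\big),\qquad
r=\Big\lfloor\frac{(h\ln2+\mu_0+7)N}{\lambda}\Big\rfloor+1 .
\end{equation}
Then $r<N$. Let $\mathcal C$ be the code obtained by evaluating $\cL((N-r)P_\infty)$ at $P_1,\dots,P_N$. Evaluation is injective, and $\mathcal C$ has distance at least $r$ and codimension at most $r+g$. Fix a linear complement of $\mathcal C$, and draw $\gamma_1,\dots,\gamma_N$ independently and uniformly from $\Fq\setminus\{0\}$. Every $u\in\Fq^N$ then decomposes uniquely as
\begin{equation}\label{eq:decomp}
\gamma_iu_i=v_i+f(P_i),\qquad i=1,\dots,N,
\end{equation}
with $v$ in the complement and $f\in\cL((N-r)P_\infty)$. The sketch $\sk_h(u)$ consists of the coordinates of $v$ in the complement, together with $O(N)$ bits of \emph{tags}. The tags are hashes of initial segments of the Taylor series of $f$ at $P_1$, and are defined in Section \ref{sec:prune}.

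\subsection{Performance Guarantee}

\begin{thm}[Recovery from soft information]\label{thm:soft}
Fix $S$ sufficiently large and $h\in(0,S/2]$, and let $N=(p-1)p^\nu$ be sufficiently large. The random map $\sk_h$ has output length $(2h+O(\log S))N$, and can be sampled and evaluated in time polynomial in $N$. Moreover:
\begin{enumerate}[(a)]
\item For any $u\ne u'$, we have $\mathbb P\big(\sk_h(u)=\sk_h(u')\big)\le2^{-2hN}$.
\item There is a decoder for which the following holds with probability at least $1-2^{-N}$. For all cost functions $c_1,\dots,c_N$ and every sketch value, the decoder runs in polynomial time. It outputs a list containing every $u$ that has this sketch value and satisfies $\sum_ic_i(u_i)\le hN$.
\end{enumerate}
\end{thm}
\begin{proof}
The proof is given in Section \ref{sec:proof_soft}.
\end{proof}

\paragraph*{Remarks}
\begin{enumerate}
\item The factor $2$ is the ratio $\log q/\log d$. The decoder works with $d$ derivatives of $f$. Each derivative adds about $N/p$ poles, so $d$ cannot much exceed $p=\sqrt q$.
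\item The greedy bound \eqref{eq:GV} also has a factor $2$, because two confusable words may be $2t$ edits apart. Part (a) lets the same bits pay for efficient decoding and for uniqueness.
\end{enumerate}

\section{Efficient Coding Scheme for Edit Errors}\label{sec:scheme}

Let $S$ be the least power of two with $S\ge\delta^{-8}$, and let $\kappa=4\log S$, which is of order $L$. Take $N$ as in Section \ref{sec:ag}, and put $k=NS$ and $t=\lfloor\delta k\rfloor$. A string $x\in\bits^k$ is divided into blocks $x_1,\dots,x_N$ of length $S$. Symbols of at most $2S$ bits are identified with elements of $\Fq$.

Suppose that $\ed(x,y)\le t$. For the analysis, fix an optimal alignment of $x$ and $y$. It splits $y$ into pieces $y_i=y(a_i,a_{i+1}]$, where $y_i$ arises from $x_i$ by $m_i$ edits and $\sum_im_i\le t$. A receiver who knew roughly where each piece starts could describe $x$ in about $tL$ bits, and Theorem \ref{thm:soft} would then apply. The difficulty is that $a_i$ may be far from $(i-1)S$.

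\subsection{Locators and Alignment}

A word of length $S$ is \emph{rich} if its substrings of length $\kappa$ are all distinct.

\begin{definition}\label{def:loc}
A \emph{locator with tolerance} $\rho\le1/2$ assigns to each $w\in\bits^S$ a fingerprint $\pi(w)$, and to each fingerprint $\varphi$ an acceptance set $\cA(\varphi)\subseteq\bits^S$, such that:
\begin{enumerate}[(L1)]
\item if $w$ is rich, then $\cA(\pi(w))$ contains every word of length $S$ within $2\rho S$ edits of $w$;
\item the set $\cA^+(\varphi)$ of words of length $S$ within $2\rho S$ edits of $\cA(\varphi)$ has density at most $2^{-\sqrt S}$.
\end{enumerate}
Given guesses $o_1,\dots,o_N$ for the starting points, block $i$ is \emph{$\rho$-tracked} if $x_i$ is rich, $m_i\le\rho S$ and $|o_i-a_i|\le2S$.
\end{definition}

\begin{lem}[Alignment]\label{lem:align}
For every locator with tolerance $\rho$ there is a set of strings, of density $1-2^{-\Omega(k)}$ and decidable in polynomial time, with the following property. If $x$ lies in this set and $\ed(x,y)\le t$, then from $y$ and $\pi(x_1),\dots,\pi(x_N)$ one can compute, in polynomial time, guesses for which all but $15\delta N/\rho$ blocks are $\rho$-tracked.
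\end{lem}

We use two kinds of locator. For the first kind, the receiver's uncertainty about the fingerprint is only $O(\theta\kappa)$ bits per edit. In particular, the fingerprint can be conveyed without conveying where the edits are.

\begin{lem}[Soft fingerprints]\label{lem:finger}
For $\theta\in[\delta,1/\kappa]$ there is a locator with tolerance $\theta/(64\kappa)$ whose fingerprints have $O(\theta^2S+\sqrt S)$ bits. Moreover, for every word $z$ of length at most $2S$ and every integer $m\in[0,S]$, the rich words within $m$ edits of $z$ have at most $2^{O(\theta\kappa m+\sqrt S)}$ distinct fingerprints.
\end{lem}

\begin{lem}[Prefix fingerprints]\label{lem:prefix}
For $\rho\in[S^{-1/4},2^{-11}]$, the first $\lceil2^{10}\rho S\rceil$ bits of a word are the fingerprint of a locator with tolerance $\rho$.
\end{lem}

These lemmas are proved in Section \ref{sec:proof_edit}. We also need a coloring $\chi_\rho$ of $\bits^S$ that gives different colors to distinct words within $2\rho S$ edits of each other. By \eqref{eq:ball}, greedy coloring achieves this with colors of $\lceil\log V_S(2\rho S)\rceil=O(\rho S\log(1/\rho))$ bits.

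\subsection{Multistage Sketch and Decoding}\label{sec:stages}

The sketch is built in stages. Each stage maps every block to a symbol, and applies an independent copy of the sketch of Theorem \ref{thm:soft} to the vector of symbols. Below, $C$ is a sufficiently large absolute constant.

\paragraph{Stage A (synchronization)} There is one step for each $\theta=\delta,2\delta,4\delta,\dots$ not exceeding $1/\kappa$. The symbol is the soft fingerprint with parameter $\theta$, and the budget is $C(\theta\kappa\delta S+\sqrt S)$. Let $\rho_*$ be the tolerance of the last step. It is of order $L^{-2}$.

\paragraph{Stage B (main stage)} The symbol of block $i$ is $(\chi_{\rho_*}(x_i),g_i(x_i))$. Here $g_1,\dots,g_N$ are independent, uniformly random functions whose outputs have the same length as the colors. The budget is $\delta S(L+C\log L)$.

\paragraph{Stage C (dense regions)} There is one step for each $\rho=2\rho_*,4\rho_*,\dots$ not exceeding $2^{-11}$. The symbol consists of the prefix fingerprint with tolerance $\rho$ and the color $\chi_\rho(x_i)$. The budget is $C\delta S\log L$.

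\paragraph{Stage D (remaining blocks)} The symbol is the block itself, and the budget is $C\delta S$.

\medskip
Finally we append a uniformly random linear hash of $x$ with $\lceil Ct\log L\rceil$ bits. Let $\sk(x)$ denote the whole sketch.

The decoder works through the stages in order. In each step it forms cost functions from $y$ and from what it has recovered so far, calls the decoder of Theorem \ref{thm:soft}, and branches over the resulting list. Whenever it recovers fingerprints, it updates the guesses $o_i$ by Lemma \ref{lem:align}. Thus the tolerance doubles repeatedly, and the bound on the number of untracked blocks is halved each time. The cost functions are specified in Section \ref{sec:budgets}.

Call $x$ \emph{typical} if it lies in the sets of Lemma \ref{lem:align} for all the locators used. Call $x$ \emph{isolated} if no other string of length $k$ within $2t$ edits of $x$ has the same sketch.

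\begin{thm}[Sketch for edit errors]\label{thm:edit}
The sketch $\sk$ has length $2\delta k(L+O(\log^2L))$, and can be sampled and evaluated in polynomial time. With probability $1-2^{-\Omega(k)}$ over its choice, the following hold.
\begin{enumerate}[(a)]
\item For every word $y$ of length at most $2k$ and every sketch value, the decoder runs in polynomial time. It outputs a list containing every typical $x$ that has this sketch value and satisfies $\ed(x,y)\le t$.
\item All but a fraction $2^{-\Omega(k)}$ of the strings in $\bits^k$ are typical and isolated.
\end{enumerate}
\end{thm}
\begin{proof}
The proof is given in Section \ref{sec:proof_edit}.
\end{proof}

\subsection{Code Construction and Error Analysis}

The sketch must itself pass through the channel. For this we use the following result of \cite{CJLW} (see also \cite{Hae}). For all sufficiently small $\varepsilon>0$ there are explicit binary codes of rate $1-O(\varepsilon\log^2(1/\varepsilon))$, with polynomial-time encoding and decoding, that correct a fraction $\varepsilon$ of insertions and deletions.

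\begin{thm}[Gilbert--Varshamov redundancy with efficient decoding]\label{thm:main}
Let $\delta>0$ be sufficiently small. For infinitely many $n$, a polynomial-time randomized algorithm outputs, with probability $1-2^{-\Omega(n)}$, a scheme of length $n$ for $t\ge\delta n$ edits such that
\[
1-\frac kn\le2\delta\log(1/\delta)+O\big(\delta(\log\log(1/\delta))^2\big).
\]
Its encoder and decoder run in polynomial time, and its failure probability is $2^{-\Omega(n)}$.
\end{thm}

\begin{proof}
Fix a sketch for which Theorem \ref{thm:edit} holds. Choose a constant $\alpha\in(0,\delta)$, depending only on $\delta$, such that at most a fraction $2^{-\alpha k}$ of the strings fail to be typical and isolated. Seeds have $\lfloor\alpha k/2\rfloor$ bits and are viewed as elements of $\mathbb F_{2^k}$. Let $K=\lceil4/\alpha\rceil$, and let $R$ be a uniformly random polynomial of degree less than $K$ over $\mathbb F_{2^k}$. A message $w$ with seed $s$ is mapped to $x=w+R(s)$.

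For a fixed $w$, the strings $x$ obtained from any $K$ seeds are independent and uniform. The probability that some $K$ seeds all give strings that are not typical and isolated is therefore at most $2^{\alpha kK/2}\,2^{-\alpha kK}\le2^{-2k}$. By a union bound over $w$, with probability at least $1-2^{-k}$ every message has fewer than $K$ such seeds.

The codeword is $x$ followed by $E$, where $E$ is the encoding of $(s,\sk(x))$ under the code of \cite{CJLW} with $\varepsilon=4/L$. Its length is $|E|=2\delta k(L+O(\log^2L))\ge tL$, so it corrects $4t$ insertions and deletions.

Let $x$ be typical and isolated, and let $y$ be within $t$ edits of $xE$. The last $|E|$ bits of $y$ are within $2t$ edits of $E$, and hence within $4t$ insertions and deletions of it. So the decoder recovers $s$, $\sk(x)$ and $E$. Some prefix of $y$ is within $t$ edits of $x$. The decoder applies Theorem \ref{thm:edit}(a) to every prefix, and keeps the candidates $x'$ with $\sk(x')=\sk(x)$ and $\ed(x'E,y)\le t$. The string $x$ is kept. Removing a common suffix does not change the edit distance, so every kept $x'$ satisfies $\ed(x,x')=\ed(xE,x'E)\le2t$. Since $x$ is isolated, $x'=x$, and the decoder returns $s$ and $w=x-R(s)$. The failure probability is at most $K2^{-\lfloor\alpha k/2\rfloor}$.

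This scheme corrects $\lfloor\delta k\rfloor$ edits, and $n=k+|E|\le(1+3\delta L)k$. Running the construction with $\delta(1+\sqrt\delta)$ in place of $\delta$ gives $t\ge\delta n$, and changes the redundancy only within the error term.
\end{proof}

The encoder needs randomness because we do not know how to test efficiently whether a string is isolated. With a longer sketch the test becomes possible.

\begin{cor}[Deterministic encoder]\label{cor:det}
With redundancy $4\delta\log(1/\delta)+O(\delta(\log\log(1/\delta))^2)$, Theorem \ref{thm:main} holds with a deterministic encoder that never fails.
\end{cor}
\begin{proof}
Use the sketch for the parameter $2\delta$. One of the first $K$ seeds gives a typical $x$, and the encoder finds it by testing. It then runs the decoder of Theorem \ref{thm:edit}(a) with $y=x$. The resulting list has polynomial size and contains every typical $x'$ within $2t$ edits of $x$ that has the same sketch.

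View the strings as integers. The nonzero differences $x-x'$ over the list have polynomially many prime factors in total, so some prime $\varpi$ of polynomial size divides none of them. The encoder adds $\varpi$ and $x\bmod\varpi$ to the data in $E$, which costs $O_\delta(\log n)$ bits. The decoder proceeds as before, but also discards candidates that are not typical or have the wrong residue. Only $x$ remains.
\end{proof}

\section{Proof of Theorem \ref{thm:soft}}\label{sec:proof_soft}

In this section a \emph{constant} is a number that depends on $S$ but not on $N$.

\subsection{Preliminaries}

We have $\log d\ge S-\log S-1$, $\log q\le2S+2$ and $\mu_0=O(\log S)$. Hence the $r+g$ coordinates of $v$ occupy $(2h+O(\log S))N$ bits.

For part (a), equal sketches imply that $(\gamma_i(u_i-u_i'))_i\in\mathcal C$. This is impossible if $u-u'$ has weight less than $r$. Otherwise, choose $r-1$ positions in its support and condition on the multipliers at all other positions. Since $\mathcal C$ has distance at least $r$, at most one choice of the remaining multipliers gives a codeword. The probability is thus at most $(q-1)^{-(r-1)}$. This is at most $2^{-2hN}$, because $q-1\ge d^2$ and $r-1\ge hN/\log d$.

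For part (b), we first bound the poles of derivatives. Let $f^{(j)}$ be the $j$th derivative of $f$ with respect to $\xi$. Let $(\mathrm d\xi)_0$ be the zero divisor of the differential $\mathrm d\xi$, and put $\Gamma=P_\infty+2(\mathrm d\xi)_0$. No $P_i$ lies in the support of $\Gamma$. Since $\deg(\mathrm d\xi)_0\le2g-2+2[\cF:\Fq(\xi)]$, we have
\begin{equation}\label{eq:Gamma}
\deg\Gamma\le8N/(p-1)\le N/d .
\end{equation}
Passing from a function to its differential creates no new pole and raises the order of each pole by at most one. Dividing by $\mathrm d\xi$ adds at most the poles $(\mathrm d\xi)_0$. By induction,
\begin{equation}\label{eq:poles}
f\in\cL((N-r)P_\infty)\quad\Longrightarrow\quad f^{(j)}\in\cL\big((N-r)P_\infty+j\Gamma\big).
\end{equation}

The decoder knows $v$ and the $\gamma_i$. By \eqref{eq:decomp} it can relabel each $c_i$ as a cost function for the value $f(P_i)$, and we do so from now on. Its task is to find every $f$ that has the given tags and satisfies $\sum_ic_i(f(P_i))\le hN$. For $Q\in\cF[Y_0,\dots,Y_d]$, we write $Q[f]=Q(f,f^{(1)},\dots,f^{(d)})$, and similarly for rational functions of the $Y_j$.

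\subsection{Interpolation}

Let $U$ be a sufficiently large constant, and let $W=Ud$. For $\alpha\in\mathbb Z_{\ge0}^d$, put $|\alpha|=\sum_j\alpha_j$ and $\omega(\alpha)=\sum_jj\alpha_j$. Let $\Lambda(W)$ be the number of $\alpha$ with $\omega(\alpha)\le W$. Define the multiplicities
\[
M_i(a)=\big\lfloor U\max\{\mu_i(a),0\}\big\rfloor,\qquad\text{where}\quad\mu_i(a)=\lambda-c_i(a)\ln2-\mu_0 .
\]

\begin{lem}\label{lem:interp}
From the table $(M_i(a))_{i,a}$ one can compute, in polynomial time, a nonzero $Q\in\cF[Y_0,\dots,Y_d]$ of degree at most $U(\lambda+3)$ with the following property. Every $f\in\cL((N-r)P_\infty)$ with $\sum_ic_i(f(P_i))\le hN$ satisfies $Q[f]=0$.
\end{lem}

\begin{proof}
We seek $Q$ in the form $\sum A_{\alpha_0,\alpha}Y_0^{\alpha_0}Y_1^{\alpha_1}\cdots Y_d^{\alpha_d}$, where
\[
\alpha_0\le U,\qquad\omega(\alpha)\le W,\qquad|\alpha|\le U(\lambda+2),\qquad A_{\alpha_0,\alpha}\in\cL((UN+g)P_\infty).
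\]

\emph{Unknowns.} As $U\to\infty$, lattice point counts are asymptotic to volumes, and $\Lambda(W)\sim W^d/(d!)^2$. For a uniform point of the real simplex $\{\alpha\ge0:\omega(\alpha)\le W\}$, the mean of $\alpha_j$ is $W/((d+1)j)$. So the mean of $|\alpha|$ is at most $U(\lambda+1)$. By Markov's inequality, $|\alpha|\le U(\lambda+2)$ on at least a fraction $1/(\lambda+2)$ of the simplex. For large $U$ there are therefore at least $\Lambda(W)/(2(\lambda+2))$ admissible $\alpha$. By Riemann--Roch, each coefficient ranges over a space of dimension greater than $UN$. The number of unknowns over $\Fq$ thus exceeds
\begin{equation}\label{eq:unknowns}
\frac{U^2N\Lambda(W)}{2(\lambda+2)} .
\end{equation}

\emph{Constraints.} Fix $i$ and $a$ with $M=M_i(a)>0$. Expand the coefficients of $Q$ in $T=\xi-\xi(P_i)$, introduce a new variable $Z$, and substitute
\begin{equation}\label{eq:subst}
Y_0=a-\sum_{j=1}^d\frac{(-T)^j}{j!}\,Y_j+T^{d+1}Z .
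\end{equation}
We require the result to be divisible by $T^M$. Every monomial $T^eZ^zY_1^{\alpha_1}\cdots Y_d^{\alpha_d}$ of the result has $(d+1)z\le e$ and $\omega(\alpha)\le W+e$. So the requirement consists of at most $M(M/d+1)\Lambda(W+M)$ linear equations. For large $U$ we have $M(M/d+1)\le2U^2\lambda^2/d$ and
\[
\Lambda(W+M)\le2\big(1+\mu_i(a)/d\big)^d\Lambda(W)\le2e^{\mu_i(a)}\Lambda(W)=2d\,2^{-c_i(a)}e^{-\mu_0}\Lambda(W).
\]
By Kraft's inequality, the total number of equations is at most $4U^2\lambda^2e^{-\mu_0}N\Lambda(W)$. By the choice of $\mu_0$, this is at most \eqref{eq:unknowns}. Gaussian elimination therefore finds a nonzero $Q$.

\emph{Vanishing.} Suppose that $f(P_i)=a$, and expand $f$ in $T$. Taylor's formula for $f(0)=f(T+(-T))$, with $d<p$, shows that \eqref{eq:subst} holds with $Y_j=f^{(j)}$ and some power series $Z$. So $Q[f]$ vanishes to order at least $M_i(a)$ at $P_i$. The total order of vanishing is at least
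\[
\sum_iM_i(f(P_i))\ge UN(\lambda-h\ln2-\mu_0-1).
\]
By \eqref{eq:Gamma} and \eqref{eq:poles}, the number of poles of $Q[f]$ is at most
\[
(UN+g)+U(\lambda+3)(N-r)+W\deg\Gamma\le U\big(6N+\lambda(N-r)\big).
\]
By the choice of $r$ in \eqref{eq:params}, the first quantity exceeds the second. Hence $Q[f]=0$.
\end{proof}

\subsection{Solving the Differential Equation}

In characteristic $p$, the equation $Q[f]=0$ may have exponentially many solutions. We show that their Taylor series lie on trees with little branching. From now on $T=\xi-\xi(P_1)$, and valuations are taken at $P_1$. Given a step size $b$, the \emph{truncation of depth $j$} of a power series is its reduction modulo $T^{jbp}$.

\begin{lem}\label{lem:trees}
There is a constant $b$ with the following property, where $\beta=q^{b(d+2)}$. The polynomial $Q$ of Lemma \ref{lem:interp} determines at most $U(\lambda+3)$ rooted trees, whose nodes of depth $j$ are truncations of depth $j$. Each node has at most $\beta$ children, all of which extend it. Up to depth $N$, the children of a node can be computed in polynomial time. If $f\in\cF$ is regular at $P_1$ and $Q[f]=0$, then the truncations of $f$ form a path in one of the trees.
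\end{lem}

\begin{proof}
\emph{Reduction to a nonsingular solution.} Write $\partial_j=\partial/\partial Y_j$. Starting from $Q_0=Q$, we define nonzero polynomials of strictly decreasing degree, stopping when we reach an element of $\cF$.
\begin{itemize}
\item If some $\partial_jQ_l$ is nonzero, let $Q_{l+1}=\partial_sQ_l$, where $s$ is the largest such index.
\item Otherwise $Q_l$ is a polynomial in $Y_0^p,\dots,Y_d^p$. The elements $1,T,\dots,T^{p-1}$ form a basis of $\cF$ over $\cF^p$, so $Q_l=\sum_{i<p}T^iG_i^p$ for some $G_i\in\cF[Y_0,\dots,Y_d]$. Let $Q_{l+1}$ be a nonzero $G_i$.
\end{itemize}
In the second case, $Q_l[f]=0$ implies $Q_{l+1}[f]=0$. Given a solution $f$, take the last $l$ with $Q_l[f]=0$. Step $l$ is then of the first kind, and $Q_{l+1}[f]\ne0$. We build one tree for each step of the first kind. Fix such a step, write $H=Q_l$ and $R=\partial_sH$, and consider the functions $f$ with $H[f]=0$ and $R[f]\ne0$.

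\emph{Parametrization.} Let $\mathcal R$ be the ring of elements of $\cF[Y_0,\dots,Y_d][1/R]$ that are annihilated by $\partial_j$ for all $j>s$. It contains $H$, $1/R$ and $Y_0,\dots,Y_s$. Let $\partial_\xi$ act on coefficients, and define
\[
\Phi=-\frac1R\Big(\partial_\xi H+\sum_{j<s}Y_{j+1}\partial_jH\Big),\qquad
\mathcal D=\partial_\xi+\sum_{j<s}Y_{j+1}\partial_j+\Phi\,\partial_s .
\]
Then $\Phi\in\mathcal R$, and $\mathcal D$ maps $\mathcal R$ to itself. Differentiating $H[f]=0$ gives $f^{(s+1)}=\Phi[f]$. Consequently $(\mathcal DG)[f]$ is the derivative of $G[f]$ for every $G\in\mathcal R$, and $f^{(j)}=(\mathcal D^jY_0)[f]$ for all $j$.

Put $\tau=T^p$, and write $f=\sum_{i<p}T^iz_i$ with $z_i\in\Fq[[\tau]]$. For $j<p$,
\[
f^{(j)}=\sum_{i=j}^{p-1}\frac{i!}{(i-j)!}\,T^{i-j}z_i .
\]
This system is triangular with nonzero diagonal. Solving it gives $z_i=\Theta_i[f]$, where $\Theta_0,\dots,\Theta_{p-1}$ are rational functions of $Y_0,\dots,Y_d$ that do not depend on $f$. They have a power of $R$ as a common denominator. This denominator and the numerators have degree at most a constant $\Delta$.

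Let $E=pq^b$, and let $\mathcal P$ be the space of polynomials of degree at most $E$ in $\cF[Z_0,\dots,Z_{p-1}]$. Let $\mathcal I\subseteq\mathcal P$ consist of those $G$ with $G(\Theta_0,\dots,\Theta_{p-1})=0$. Clearing denominators embeds $\mathcal P/\mathcal I$ in the polynomials of degree at most $\Delta E$ in $d+1$ variables. So, for a sufficiently large constant $b$,
\begin{equation}\label{eq:codim}
\dim_{\cF}\mathcal P/\mathcal I\le(\Delta pq^b+1)^{d+1}\le\beta .
\end{equation}

\emph{The tree.} A truncation of depth $j$ corresponds to a tuple $\zeta=(\zeta_0,\dots,\zeta_{p-1})$ of polynomials in $\tau$ of degree less than $jb$. Call $\zeta$ \emph{feasible} if there is an $\cF$-linear functional $\phi:\mathcal P\to\cF$ such that $\phi(\mathcal I)=0$, $\phi(1)=1$, and $\phi$ takes values of nonnegative valuation on all monomials of degree at most $E$ in the variables $(Z_i-\zeta_i)/\tau^{jb}$. Every truncation of one of our solutions $f$ is feasible, as witnessed by evaluation at $(z_0,\dots,z_{p-1})$. The root is the empty truncation, and the children of a node are its feasible extensions to the next depth. A node has a constant number of extensions. Testing one of them is a linear problem of constant size over the valuation ring at $P_1$; see Appendix \ref{app:impl}.

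\emph{Branching.} Let $\mathcal B$ be the additive group of polynomials in $\tau$ of degree less than $b$. The extensions of $\zeta$ are $\zeta+\tau^{jb}\eta$ with $\eta\in\mathcal B^p$. For $e\in\mathcal B$, define the Lagrange polynomial
\[
\ell_e(X)=\prod_{e'\in\mathcal B\setminus\{e\}}\frac{X-e'}{e-e'} .
\]
We claim that for $e,e''\in\mathcal B$, all coefficients of $\ell_e(e''+\tau^bX)-\mathbf 1\{e=e''\}$ have positive valuation. For $e'\ne e''$ we have
\[
e''+\tau^bX-e'=(e''-e')\Big(1+\frac{\tau^b}{e''-e'}X\Big),
\]
and $\tau^b/(e''-e')$ has positive valuation. This proves the claim when $e=e''$. When $e\ne e''$, note that $\prod_{e'\ne e}(e-e')=\prod_{e'\ne e''}(e''-e')$, since both equal the product of the nonzero elements of $\mathcal B$. So $\ell_e(e''+\tau^bX)$ equals $\tau^bX/(e''-e)$ times a polynomial whose coefficients have nonnegative valuation. This proves the claim.

For each child $\eta$, choose a witness $\phi_\eta$, and put $G_\eta=\prod_i\ell_{\eta_i}\big((Z_i-\zeta_i)/\tau^{jb}\big)\in\mathcal P$. By the claim, $\phi_{\eta'}(G_\eta)-\mathbf 1\{\eta=\eta'\}$ has positive valuation for all children $\eta,\eta'$. The matrix $(\phi_{\eta'}(G_\eta))$ is therefore invertible, and the witnesses are linearly independent. They all vanish on $\mathcal I$, so by \eqref{eq:codim} there are at most $\beta$ of them.
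\end{proof}

\subsection{Pruning the Trees}\label{sec:prune}

We now define the tags. Let $J=\lceil N/(bp)\rceil$. A function in $\cL((N-r)P_\infty)$ has fewer than $N$ poles, so it is determined by its truncation of depth $J$. Let $K$ be a sufficiently large constant multiple of $N$. Draw a $K$-wise independent hash function, with outputs of $\lceil2\log\beta\rceil$ bits, on pairs consisting of a depth $j\le J$ and a truncation of that depth. The tags of $f$ are the hashes of its truncations of depths $1,\dots,J$. Since $\log\beta=b(d+2)\log q\le5bp$, they occupy $O(N)$ bits.

The decoder explores each tree from the root down to depth $J$, and discards a node if its hash differs from the tag for that depth. For each node reached at depth $J$, it solves a linear system for $f$ and outputs the corresponding $u$. By Lemmas \ref{lem:interp} and \ref{lem:trees}, every required $u$ is output.

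It remains to bound the number of nodes kept. Fix a table of multiplicities, one of its trees, and a sequence of tags. If at least $K$ non-root nodes are kept, then some subtree consisting of the root and $K$ other nodes matches the tags. There are at most $(e\beta)^{K+1}$ such subtrees, and each matches with probability at most $\beta^{-2K}$. The number of tables, trees and tag sequences is $2^{O_S(N)}$. By the choice of $K$, a union bound shows that with probability at least $1-2^{-N}$, fewer than $K$ non-root nodes are kept in every case. This completes the proof. \qed

\section{Proof of Theorem \ref{thm:edit}}\label{sec:proof_edit}

\subsection{Construction of the Locators}

\begin{proof}[Proof of Lemma \ref{lem:finger}]
Let $G(z)$ be the set of substrings of $z$ of length $\kappa$. For $\psi:\bits^\kappa\to\{\pm1\}$, define
\[
F_\psi(z)=\sum_{s\in G(z)}\ln\big(1+\theta\psi(s)\big).
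\]
Each term has absolute value at most $2\theta$. One edit removes at most $\kappa$ elements from $G(z)$ and adds at most $\kappa$. Hence
\begin{equation}\label{eq:lip}
|F_\psi(z)-F_\psi(z')|\le4\theta\kappa\,\ed(z,z').
\end{equation}
For uniformly random $\psi$, we have $\mathbb E\,e^{F_\psi(z)}=1$ for every $z$. Put
\[
I=\tfrac{1+\theta}2\ln(1+\theta)+\tfrac{1-\theta}2\ln(1-\theta)\in[\theta^2/2,\theta^2],\qquad F_*=SI-2\sqrt S .
\]
Draw $B=\lceil e^{SI+2\sqrt S}\rceil$ independent uniform functions $\psi_1,\dots,\psi_B$. We show that with positive probability they have the following three properties.
\begin{enumerate}[(i)]
\item Every rich $w$ has $F_{\psi_j}(w)\ge F_*$ for some $j$.
\item For all $z$ with $|z|\le2S$ and all integers $m\in[0,S]$, at most $12e^{4\theta\kappa m+4\sqrt S}$ indices $j$ satisfy $F_{\psi_j}(z)\ge F_*-4\theta\kappa m$.
\item For every $j$, the mean of $F_{\psi_j}(z)$ over uniform $z\in\bits^S$ is at most $1$.
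\end{enumerate}

For (i), consider the law of $\psi$ that has density $e^{F_\psi(w)}$ with respect to the uniform law. Under it, $F_\psi(w)$ is a sum of independent terms, with mean $(S-\kappa+1)I$ and variance at most $4\theta^2S\le S/4$. By Chebyshev's inequality it lies in $[F_*,SI+\sqrt S]$ with probability at least $3/4$. Under the uniform law, this event has probability at least $\frac34e^{-SI-\sqrt S}$. So (i) fails with probability at most $2^S\exp(-\frac34e^{\sqrt S})$.

For (ii), Markov's inequality bounds the expected number of such indices by $2e^{4\theta\kappa m+4\sqrt S}$. By the Chernoff bound, six times this number is exceeded with probability at most $2^{-e^{\sqrt S}}$. This is small enough for a union bound over $z$ and $m$.

For (iii), let $\pi_s=\mathbb P(s\in G(z))$. Then $\sum_s\pi_s^2\le S2^{-\kappa}\cdot S=S^{-2}$. The mean in (iii) equals $\sum_s\pi_s\ln(1+\theta\psi_j(s))$, whose expectation over $\psi_j$ is negative. By Hoeffding's inequality it exceeds $1$ with probability at most $e^{-2S^2}$, and $B\le e^S$.

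Fix functions with these properties. The fingerprint of $w$ is the first index $j$ that maximizes $F_{\psi_j}(w)$. It has $O(\theta^2S+\sqrt S)$ bits, and the count in the lemma follows from (i), (ii) and \eqref{eq:lip}.

Let $\cA(j)=\{z\in\bits^S:F_{\psi_j}(z)\ge SI/2\}$ and $\rho=\theta/(64\kappa)$. By \eqref{eq:lip}, $2\rho S$ edits change $F_{\psi_j}$ by at most $\theta^2S/8\le SI/4$. Also $2\sqrt S\le SI/4$, because $\theta^2S\ge\delta^{-2}\sqrt S$. This gives (L1). Every word in $\cA^+(j)$ has $F_{\psi_j}\ge SI/4\ge\theta^2S/8$. By (iii), \eqref{eq:lip} and McDiarmid's inequality, the density of such words is at most $\exp(-\theta^2S/(2048\kappa^2))\le2^{-\sqrt S}$. This gives (L2).
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:prefix}]
Let $\ell=\lceil2^{10}\rho S\rceil$. Accept a word if its first $\ell$ bits are within $4\rho S$ edits of the fingerprint. If two words of length $S$ are within $m$ edits of each other, then their prefixes of length $\ell$ are within $2m$ edits. This gives (L1). It also shows that every word in $\cA^+$ has its prefix within $8\rho S\le\ell/128$ edits of the fingerprint. By \eqref{eq:ball}, the density of such words is at most $(45\cdot128)^{\ell/128}2^{-\ell}\le2^{-\ell/2}\le2^{-\sqrt S}$.
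\end{proof}

\subsection{Proof of Lemma \ref{lem:align}}

\paragraph{The set of strings} Let $K=\lceil\delta N\rceil$. A \emph{forward echo} in $x$ is a sequence of pairs $(i_1,s_1),\dots,(i_K,s_K)$ such that $i_1<\dots<i_K$, $s_{l+1}\ge s_l+S$, and
\[
i_lS\le s_l\le k-S,\qquad x(s_l,s_l+S]\in\cA^+(\pi(x_{i_l}))\qquad\text{for all }l.
\]
A \emph{backward echo} is defined in the same way, but with $0\le s_l\le(i_l-2)S$, so that each window lies to the left of its block. The set in the lemma consists of the strings that have no echo and at most $\delta N$ blocks that are not rich. Membership can be decided by dynamic programming.

Let $x$ be uniform, and expose its bits from left to right. In a candidate forward echo, the $l$th window lies to the right of block $i_l$ and of all earlier blocks and windows. By (L2), the candidate is an echo with probability at most $2^{-K\sqrt S}$. There are at most $2^N\binom kK\le2^N(eS/\delta)^K$ candidates, and $\sqrt S\ge\delta^{-4}$. So a forward echo exists with probability at most $2^{-N}$. The same holds for backward echoes, exposing the bits from right to left.

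Two substrings of length $\kappa$ at different positions coincide with probability $2^{-\kappa}$, even if they overlap. So the blocks fail to be rich independently, each with probability at most $S^{-2}$. By the Chernoff bound, the set has density $1-2^{-\Omega(k)}$.

\paragraph{The algorithm} A \emph{matching} is a set of pairs $(i,o_i)$, with distinct indices $i$ and $0\le o_i\le|y|-S$, such that $y(o_i,o_i+S]\in\cA(\pi(x_i))$, and $o_{i'}\ge o_i+S/2$ whenever $i'>i$. The decoder finds a largest matching by dynamic programming. Unmatched blocks receive arbitrary guesses.

Call block $i$ \emph{light} if $m_i\le\rho S$. At most $\delta N/\rho$ blocks are not light. For a light block with $a_i+S\le|y|$, the window $y(a_i,a_i+S]$ is within $2\rho S$ edits of $x_i$. Light pieces have length at least $S/2$, so at most one light block has $a_i+S>|y|$. By (L1), the other light and rich blocks form a matching with $o_i=a_i$. Hence the largest matching leaves at most $\delta N/\rho+\delta N+1$ blocks unmatched.

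\paragraph{False matches} View the alignment as a monotone path from $(0,0)$ to $(k,|y|)$. For each position $o$ of $y$, choose a point $(\sigma(o),o)$ on this path. Call a matched pair \emph{damaged} if the path has more than $\rho S$ edits between the points for $o_i$ and $o_i+S$. Alternate windows of a matching are disjoint, so at most $2\delta N/\rho$ pairs are damaged.

Consider the undamaged pairs for which block $i$ is light and $o_i>a_i+2S$. For such a pair, $o_i>a_{i+1}$, and hence $\sigma(o_i)\ge iS$. If the window $x(\sigma(o_i),\sigma(o_i)+S]$ lies inside $x$, then it is within $2\rho S$ edits of $y(o_i,o_i+S]$, and so it belongs to $\cA^+(\pi(x_i))$.

List these pairs in increasing order. Moving two places along the list increases $o_i$ by at least $S$, and therefore increases $\sigma(o_i)$ by at least $(1-\rho)S$. So every fourth pair gives disjoint windows of $x$, of which at most one runs past the end of $x$. Since $x$ has no forward echo, the list has at most $4K$ pairs.

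The undamaged pairs with a light block and $o_i<a_i-2S$ are treated in the same way. We use the windows of $x$ that end at $\sigma(o_i+S)\le(i-1)S$, and the absence of backward echoes.

A block that is not tracked is unmatched, not rich, not light, damaged, or in one of these two lists. The number of such blocks is at most $4\delta N/\rho+2\delta N+1+8K\le15\delta N/\rho$. \qed

\subsection{The Budgets Suffice}\label{sec:budgets}

We prove part (a). There are $O(L)$ steps, so with probability $1-2^{-\Omega(k)}$ the event in Theorem \ref{thm:soft}(b) holds for all of them. The decoder then runs in polynomial time on every branch, and the number of branches is polynomial.

Let $x$ be typical, and consider the branch on which all earlier steps have returned the symbols of $x$. We must show that the total cost of the current symbols is within budget. In every step, a description begins with a flag bit, followed either by the symbol itself or by a short description that is available when the block is tracked. A short description begins with $a_i-o_i$, $|y_i|$ and $m_i$. These take $O(\log S)$ bits and identify the piece $y_i$.

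\paragraph{Stage A} In the first step there are no guesses, and all symbols are described in full. This costs $O(\delta^2S+\sqrt S)$ bits per block, which is within budget.

In a later step with parameter $\theta$, the current guesses come from the locator with tolerance $\theta/(128\kappa)$. By Lemma \ref{lem:align}, a fraction $O(\delta\kappa/\theta)$ of the blocks are untracked, and each costs $O(\theta^2S+\sqrt S)$ bits. For a tracked block we give the index of its fingerprint among those counted in Lemma \ref{lem:finger} for $(y_i,m_i)$. This costs $O(\theta\kappa m_i+\sqrt S)$ bits. Since $\sum_im_i\le\delta SN$, the average cost is $O(\theta\kappa\delta S+\sqrt S)$.

\paragraph{Stage B} For a tracked block we give the index of $x_i$ among the words within $m_i$ edits of $y_i$, which determines its symbol. By \eqref{eq:ball} and concavity, these indices cost at most
\[
\sum_{i\text{ tracked}}\big\lceil\log V_S(m_i)\big\rceil\le\delta SN\log(45/\delta)+N
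\]
bits in total. A fraction at most $15\delta/\rho_*$ of the blocks are untracked, and each costs $O(\rho_*S\log(1/\rho_*))$ bits. The average cost is therefore at most $\delta S(L+O(\log L))$.

\paragraph{Stages C and D} Suppose that the decoder knows the colors $\chi_{\rho}(x_i)$, and has guesses for which all but $15\delta N/\rho$ blocks are $\rho$-tracked. After Stage B this holds with $\rho=\rho_*$. A tracked block $x_i$ is then the only word of its color within $\rho S$ edits of $y_i$. So any function of it can be described with $O(\log S)$ bits.

In the step of Stage C with tolerance $2\rho$, an untracked block costs $O(\rho S\log(1/\rho))$ bits. The average cost is thus $O(\delta S\log L)$. This step supplies the colors $\chi_{2\rho}(x_i)$ and the prefix fingerprints. By Lemmas \ref{lem:align} and \ref{lem:prefix}, the hypothesis then holds for $2\rho$.

At the end of Stage C we have $\rho>2^{-12}$, so only a fraction $O(\delta)$ of the blocks are untracked. The average cost in Stage D is $O(\delta S)$, and this stage returns $x$.

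\paragraph{Length of the sketch} The budgets of Stage A form a geometric series, apart from the terms $C\sqrt S$, and they sum to $O(\delta S)$. Stage C has $O(\log L)$ steps. The overhead of $O(N\log S)$ bits per step in Theorem \ref{thm:soft} totals $O(NL^2)\le\delta k$. Including the final hash, the length is $2\delta k(L+O(\log^2L))$.

\subsection{Most Strings Are Isolated}

By Lemma \ref{lem:align}, all but a fraction $2^{-\Omega(k)}$ of the strings are typical. To finish part (b), fix any $x$. We bound the expected number of $x'\ne x$ with $\ed(x,x')\le2t$ and $\sk(x')=\sk(x)$.

First consider the $x'$ whose vector of Stage B symbols differs from that of $x$. Condition on $g_1,\dots,g_N$. There are at most $V_k(2t)\le2^{2t(L+6)}$ such strings. The Stage B budget satisfies $hN\ge t(L+7)$. By Theorem \ref{thm:soft}(a), the expected number that have the same sketch as $x$ is at most $2^{-2t}$.

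Next consider the $x'$ with the same Stage B symbols as $x$, so that $g_i(x_i')=g_i(x_i)$ for all $i$. For each such $x'$ there is a splitting $x=z_1\cdots z_N$ for which the distances $m_i'=\ed(z_i,x_i')$ sum to at most $2t$. Since $\big||z_i|-S\big|\le m_i'$, the sequence $(m_i',|z_i|)_i$ takes at most $2^{N+2t}3^{2t}$ values. Fix one such sequence, which determines the $z_i$.

The outputs of $g_i$ have at least $\log V_S(\rho_*S)$ bits. If $m_i'\le\rho_*S$, the expected number of choices for $x_i'$ is thus at most $2$, namely $x_i$ itself and at most one chance collision. If $m_i'>\rho_*S$, the number of choices is at most $(45/\rho_*)^{m_i'}$. This follows from \eqref{eq:ball} when $m_i'\le S$, and from the trivial bound $2^S$ otherwise. The $g_i$ are independent and $N\le t$, so the expected number of such $x'$ is at most
\[
2^{N+2t}\,3^{2t}\cdot2^N(45/\rho_*)^{2t}=2^{O(t\log L)} .
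\]
The final linear hash is independent of the $g_i$. For large $C$, it reduces this expectation to at most $2^{-2t}$.

Hence each $x$ fails to be isolated with probability at most $2^{1-2t}$. By Markov's inequality, with probability at least $1-2^{1-t}$ the fraction of strings that are not isolated is at most $2^{-t}$. \qed

\section{Conclusion and Future Work}

We have shown that, at high rate, the leading term of the Gilbert--Varshamov bound for edit errors can be attained with polynomial-time encoding and decoding. The construction aligns the received word at negligible cost, and then uses a single algebraic sketch both to decode and to separate confusable strings.

Three questions remain. The first is whether the constant $2$ can be attained with a deterministic encoder, for which we obtain only $4$, and with an explicit construction. The second is whether the bound can be attained efficiently when $\delta$ is not small. The third concerns list decoding, where random codes need only half the redundancy in \eqref{eq:GV}. Reaching that value by our method would require replacing the factor $2$ in Theorem \ref{thm:soft} by $1$.

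\appendix
\section{Implementation Details}\label{app:impl}

The locators and colorings depend only on $\delta$, and are found by exhaustive search. The same is true of the finitely many values taken by the multiplicities in Lemma \ref{lem:interp}. A $K$-wise independent hash function is obtained by truncating the values of a random polynomial of degree less than $K$ over a sufficiently large binary field.

The places $P_1,\dots,P_N$ lie above places of $\Fq(\xi)$ that split completely. Expansions of the generators of the tower at these places, and hence of the bases from \cite{Shum}, are computed to any polynomial precision by Hensel lifting.

In Lemma \ref{lem:trees}, elements of $\cF$ are represented by truncated Laurent series at $P_1$. Define the degree of an element to be the degree of its pole divisor. A nonzero element has valuation at most its degree in absolute value. A field operation, a differentiation, or the extraction of a component over $\cF^p$ turns elements of degree at most $D'$ into elements of degree $O_S(D'+N)$. Each feasibility test applies a constant number of these operations to inputs of degree $O_S(N^2)$. Series with $O_S(N^2)$ terms therefore suffice to decide exactly whether an element is zero, and to compute its valuation.

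The unknowns in a feasibility test are the values of $\phi$ on the rescaled monomials. They must satisfy a linear system over $\cF$ of constant size, and must lie in the valuation ring at $P_1$. This is decided by reducing the system to diagonal form, each time choosing a pivot of least valuation.

\end{document}
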